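\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,parskip}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Edge-coloring $K_n$ with few colors: a cube-root bound for $f(n,4,3)$\\ and a unique color in every clique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $f(n,p,q)$ be the least number of colors in an edge-coloring of $K_n$ in which every $K_p$ receives at least $q$ colors. In 1998, Mubayi \cite{Mubayi} proved $f(n,4,3)\le \exp(O(\sqrt{\log n}))$. Later subpolynomial colorings for this problem, and for Alon's problem on odd color classes, descend from his construction.

We give two new constructions. The first breaks the square-root barrier: we prove $f(n,p,p-1)\le\exp((\log n)^{1/3+o(1)})$ for $p=4,5,6$. The exponent $1/3$ is optimal for a class of constructions containing both Mubayi's and ours. The second uses $\exp((\log n)^{1-1/\lfloor\log_2 t\rfloor+o(1)})$ colors and gives every $K_t$ a color which appears exactly once. This proves a conjecture of Conlon and Yip. For all large $t$ it also improves the known bounds for $f(n,t,t-1)$, for odd colorings of $K_t$, and for $K_t$-codes.
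\end{abstract}

\section{Introduction}

We study three conditions on the cliques in an edge-coloring of $K_n$. The \emph{generalized Ramsey number} $f(n,p,q)$ is the least number of colors for which every $K_p$ can be given at least $q$ colors. Following Bennett, Heath, and Zerbib \cite{BHZ}, we write $g(K_n,K_t)$ for the least number of colors for which every $K_t$ can be given a color class of odd size. Finally, let $u(n,t)$ be the least number of colors for which every clique on at least $2$ and at most $t$ vertices can be given a color class of size one.

Erd\H{o}s and Gy\'arf\'as \cite{EG} showed that $f(n,p,p)$ grows polynomially in $n$ and asked whether $f(n,p,p-1)$ does as well. In the first nontrivial case, Mubayi \cite{Mubayi} showed that it does not, by proving
\begin{equation}\label{eq:mubayi}
f(n,4,3)\le \exp\big(O(\sqrt{\log n})\big).
\end{equation}
Eichhorn and Mubayi \cite{EM} obtained the same bound for $f(n,5,4)$. Conlon, Fox, Lee, and Sudakov \cite{CFLS} then showed, for every fixed $p\ge4$, that
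\begin{equation}\label{eq:cfls}
f(n,p,p-1)\le \exp\big((\log n)^{1-1/(p-2)+o(1)}\big).
\end{equation}
In the other direction, Fox and Sudakov \cite{FS} proved $f(n,4,3)=\Omega(\log n)$, improving on Kostochka and Mubayi \cite{KM}. To our knowledge, the exponent $1/2$ in \eqref{eq:mubayi} has not been lowered since 1998. Our first result lowers it to $1/3$.

\begin{theorem}\label{thm:cube}
For $p\in\{4,5,6\}$ we have
\[f(n,p,p-1)\le \exp\left(O\big((\log n)^{1/3}(\log\log n)^{2/3}\big)\right).\]
\end{theorem}

Thus $r$ colors suffice to avoid a two-colored $K_4$ on $\exp((\log r)^{3-o(1)})$ vertices, where \eqref{eq:mubayi} gives $\exp(\Omega((\log r)^2))$ vertices.

Both Mubayi's coloring and ours have two parts, a label and a profile. When two edges have the same label, the profile is not constant on the four pairs between them. In Mubayi's coloring the vertices are words, the label is the first coordinate of disagreement together with the two letters there, and the profile is the set of all coordinates of disagreement. In ours, the label describes the two letters only by their color in the Modified CFLS coloring of \cite{CH1,BHZ}, which is much shorter. The new observation is that this color still forces a strict inequality between Hamming distances. The following definition covers both constructions.

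\begin{definition}\label{def:scheme}
An \emph{$h$-scheme} on a set $V$ consists of an edge-coloring $\kappa$ of the complete graph on $V$ and a function $\pi$ on $V\times V$, each taking at most $h$ values, such that:
\begin{enumerate}
\item[(S1)] every $X\subseteq V$ with $|X|\ge2$ contains disjoint sets $A,B$, each of size at least $|X|/h$, such that $\kappa$ is constant on the edges between $A$ and $B$;
\item[(S2)] if $\kappa(ab)=\kappa(cd)$, then $\pi$ is not constant on $\{a,b\}\times\{c,d\}$.
\end{enumerate}
\end{definition}

We show that the exponent $1/3$ is best possible for constructions of this kind.

\begin{theorem}\label{thm:scheme}
The least $h$ for which there is an $h$-scheme on $n$ vertices is $\exp\big((\log n)^{1/3+o(1)}\big)$.
\end{theorem}

Our second construction treats cliques of every size. The interest in $g(K_n,K_t)$ comes from the graph-codes of Alon \cite{Alon}. A \emph{$K_t$-code} is a family of graphs on $[n]$ in which no symmetric difference of two members is a copy of $K_t$. Let $d_{K_t}(n)$ be the largest proportion of all graphs on $[n]$ that such a family can contain. Upper bounds on $g(K_n,K_t)$ give lower bounds on $d_{K_t}(n)$; see \cite{Alon,Versteegen}.

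The bound $g(K_n,K_4)=n^{o(1)}$ follows from work of Cameron and Heath \cite{CH2}. The case of $K_5$ was proved in \cite{BHZ} and independently by Ge, Xu, and Zhang \cite{GXZ}. Yip \cite{Yip} obtained the bound $\exp(O((\log n)^{2/3}))$ for $K_8$, and Li, Yan, and Ye \cite{LYY} obtained it for $K_9$ and $K_{12}$. The general case was settled very recently.

\begin{theorem}[Zhang \cite{Zhang}]\label{thm:zhang}
For every fixed $t\ge4$ we have $g(K_n,K_t)\le\exp\big(O_t((\log n)^{1-1/t})\big)$.
\end{theorem}

The proof of Theorem \ref{thm:zhang} is a parity argument and does not produce a color class of size one. Conlon and Yip (see \cite{Yip}) conjectured that $n^{o(1)}$ colors suffice for this stronger conclusion, or equivalently that $u(n,t)=n^{o(1)}$ for every fixed $t$. Yip proved this for $t\le5$ and reports an unpublished proof of Conlon for $t\le7$. We prove the conjecture for all $t$.

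\begin{theorem}\label{thm:unique}
There is an absolute constant $C$ such that for all $n\ge16$ and $t\ge4$, with $k=\lfloor\log_2t\rfloor$, we have
\[u(n,t)\le\exp\left(C(\log n)^{1-1/k}(\log\log n)^{1/k}\right).\]
\end{theorem}

By observations from \cite{Alon,Yip}, this has the following consequences.

\begin{corollary}\label{cor:all}
Fix $t\ge4$ and let $k=\lfloor\log_2t\rfloor$. Each of $f(n,t,t-1)$, $g(K_n,K_t)$, and $1/d_{K_t}(n)$ is at most
\[\exp\left(O_t\big((\log n)^{1-1/k}(\log\log n)^{1/k}\big)\right).\]
\end{corollary}

In \eqref{eq:cfls} and Theorem \ref{thm:zhang}, the exponent of $\log n$ is below $1$ by about $1/t$. Corollary \ref{cor:all} increases this saving to at least $1/\log_2t$. For example, it gives the exponent $2/3$ for $8\le t\le15$ and $3/4$ for $16\le t\le31$. For $t\in\{4,5,8,9,12\}$ it matches the bounds on $g(K_n,K_t)$ in \cite{Yip,LYY}, apart from the power of $\log\log n$.

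Several questions are not settled here. Theorem \ref{thm:scheme} concerns schemes only and is not a lower bound on $f(n,4,3)$. Our proof of Theorem \ref{thm:cube} does not exclude a $K_4$ made of three monochromatic perfect matchings, and we do not know whether the exponent $1/2$ can be lowered for $g(K_n,K_4)$. We also do not resolve Alon's question of whether $d_{K_4}(n)=o(1)$.

We prove Theorem \ref{thm:cube} in Section \ref{sec:cube} and Theorem \ref{thm:scheme} in Section \ref{sec:scheme}. Section \ref{sec:unique}, which can be read independently, contains the proofs of Theorem \ref{thm:unique} and Corollary \ref{cor:all}.

\section{Proof of Theorem \ref{thm:cube}}\label{sec:cube}

Let $m\ge2$ be an integer, and put $w=\lceil m\log_2m\rceil$ and $N=m^2w$. Our vertices are the $m\times m$ arrays $x=(x_{ij})$ whose \emph{cells} $x_{ij}$ belong to $\{0,1\}^w$. Reading an array row by row gives a binary string of length $N$, and we order these strings lexicographically. For $x\ne y$, let $\delta(x,y)\in[N]$ be the first position at which they differ. For any arrays $x,y$ and any row $i\in[m]$, let
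\[d_i(x,y)=|\{j\in[m]:x_{ij}\ne y_{ij}\}|.\]

Suppose $x<y$, and let position $\delta(x,y)$ lie in cell $j$ of row $i$. For each $\ell\in[m]$ we define a \emph{witness} $\sigma_\ell$. If $x_{i\ell}=y_{i\ell}$, set $\sigma_\ell=0$. Otherwise set $\sigma_\ell=(b,\varepsilon)$, where $b\in[w]$ is the first position at which $x_{i\ell}$ and $y_{i\ell}$ differ and $\varepsilon$ is the bit of $x_{i\ell}$ in that position. The \emph{label} and the \emph{profile} of $xy$ are
\[\kappa(xy)=(i,x_{ij},y_{ij},\sigma_1,\ldots,\sigma_m)\qquad\text{and}\qquad\pi(x,y)=\big(d_1(x,y),\ldots,d_m(x,y)\big).\]
We give $xy$ the color
\[\psi(xy)=\big(\kappa(xy),\pi(x,y)\big).\]
The profile is symmetric, and the same formula defines it on all ordered pairs of arrays. The label determines $j$, which is the least $\ell$ with $\sigma_\ell\ne0$, and hence it determines $\delta(x,y)$.

The number of colors is at most
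\[m\cdot4^w(2w+1)^m\cdot(m+1)^m=\exp(O(m\log m)).\]
Given a large $n$, take the least $m$ with $2^N\ge n$ and keep any $n$ of the arrays. Since $N\ge m^3\log_2m$, we have $m=O((\log n/\log\log n)^{1/3})$. Therefore
\begin{equation}\label{eq:size}
m\log m=O\big((\log n)^{1/3}(\log\log n)^{2/3}\big),
\end{equation}
so $\psi$ uses the required number of colors. Its main property is the following.

\begin{lemma}\label{lem:distance}
Let $x<y$ and $x'<y'$ satisfy $\kappa(xy)=\kappa(x'y')$, and let $i$ be the row named in this label. Then
\[d_i(x',x)<d_i(x',y)\qquad\text{and}\qquad d_i(y',y)<d_i(y',x).\]
\end{lemma}

\begin{proof}
We compare $d_i(x',x)$ with $d_i(x',y)$ one cell at a time. If $\sigma_\ell=0$, then $x_{i\ell}=y_{i\ell}$, so cell $\ell$ contributes equally to the two distances. If $\sigma_\ell=(b,\varepsilon)$, then in position $b$ the cell $x'_{i\ell}$ has the bit $\varepsilon$ and the cell $y_{i\ell}$ has the bit $1-\varepsilon$. In this case cell $\ell$ contributes $1$ to $d_i(x',y)$ and at most $1$ to $d_i(x',x)$.

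For $\ell=j$ we have $\sigma_j\ne0$, and the label also gives $x'_{ij}=x_{ij}$. So cell $j$ contributes $1$ to $d_i(x',y)$ and $0$ to $d_i(x',x)$. This proves the first inequality. The second follows in the same way, with $x,x'$ exchanged with $y,y'$.
\end{proof}

Since the profile is part of the color, we immediately obtain the next lemma.

\begin{lemma}\label{lem:star}
Let $x,y,z$ be distinct vertices. If $z$ is incident to an edge of color $\psi(xy)$, then $\psi(zx)\ne\psi(zy)$.
\end{lemma}

We can now count the colors in a small clique. For a vertex set $S$, let $C(S)$ be the set of colors on the edges inside $S$.

\begin{lemma}\label{lem:count}
If $1\le|S|\le6$, then $|C(S)|\ge|S|-1$.
\end{lemma}

\begin{proof}
We use induction on $|S|$, the case $|S|=1$ being trivial. Let $s$ be the first position at which the strings in $S$ do not all agree. Split $S$ by the bit in position $s$ into nonempty sets $A$ and $B$, named so that $|A|\ge|B|$. Edges between $A$ and $B$ have $\delta=s$, and edges inside $A$ or $B$ have $\delta>s$. Hence the colors between $A$ and $B$, which we call \emph{crossing colors}, lie outside $C(A)\cup C(B)$. By induction $|C(A)|\ge|A|-1$, so it is enough to find $|B|$ colors of $S$ outside $C(A)$.

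If $|B|=1$, any crossing color will do.

Suppose $B=\{x,y\}$. If $\psi(xy)\notin C(A)$, take $\psi(xy)$ and one crossing color. Otherwise some $z\in A$ is incident to an edge of color $\psi(xy)$, and Lemma \ref{lem:star} gives two crossing colors.

The remaining case is $|A|=|B|=3$. The previous paragraph, applied to two vertices of $B$, gives two colors outside $C(A)$. So $|C(S)|\ge5$ if $|C(A)|=3$, and we may assume $|C(A)|=2$. Then some $z\in A$ is incident to both colors of $C(A)$. Recall that $|C(B)|\ge2$ by induction.
\begin{itemize}
\item If $|C(B)\setminus C(A)|\ge2$, take two of these colors and one crossing color.
\item If $|C(B)\setminus C(A)|=1$, then some edge of $B$ has its color in $C(A)$, and Lemma \ref{lem:star} gives two crossing colors. Take these and the color in $C(B)\setminus C(A)$.
\item If $C(B)\subseteq C(A)$, then by Lemma \ref{lem:star} the three edges from $z$ to $B$ have distinct colors.
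\end{itemize}
In each case we have three colors outside $C(A)$.
\end{proof}

Theorem \ref{thm:cube} follows from Lemma \ref{lem:count} and \eqref{eq:size}. \qed

\section{Proof of Theorem \ref{thm:scheme}}\label{sec:scheme}

The upper bound follows from \eqref{eq:size} and the next lemma, since a scheme restricts to a scheme on any subset of its vertices.

\begin{lemma}
The pair $(\kappa,\pi)$ from Section \ref{sec:cube} is an $h$-scheme with $h=\exp(O(m\log m))$.
\end{lemma}

\begin{proof}
We have already counted the values of $\kappa$ and $\pi$, and Lemma \ref{lem:distance} gives (S2). For (S1), let $X$ be a set of at least two arrays. Go through the $N$ positions in order, each time keeping the strings which have a majority bit in that position. One string remains at the end, so some step discards at least $|X|/(2N)$ strings and keeps at least as many. The two parts at this step are sets $A,B$ such that $x<y$ for all $(x,y)\in A\times B$ and $\delta$ is constant on $A\times B$. Let this position lie in cell $j$ of row $i$. Shrinking each set by a factor of at most $2^w$, we may assume that this cell is constant on $A$ and constant on $B$.

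We next make the witness $\sigma_\ell$ constant, for one $\ell$ at a time. Let $A,B$ be the sets at the start of this round, and scan the $w$ positions of cell $\ell$ of row $i$. Call a bit \emph{heavy for $A$} if at least $|A|/(4w)$ of the remaining members of $A$ have this bit in the current position, and similarly for $B$. We will always retain at least $3/4$ of each set, so each set has a heavy bit.

If some bit is heavy for $A$ and the opposite bit is heavy for $B$, keep the corresponding members and stop. Otherwise both sets have the same unique heavy bit, and we discard the members with the other bit and continue. Each such step discards less than a $1/(4w)$ fraction of each set. If we never stop, then all remaining arrays agree on the whole cell. In either case $\sigma_\ell$ is now constant, and each set has shrunk by a factor of at most $4w$.

After $m$ rounds the label is constant between the two sets, and each has size at least $|X|/(2N\cdot2^w(4w)^m)$.
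\end{proof}

For the lower bound, fix an $h$-scheme $(\kappa,\pi)$ on a set $V$ of $n\ge2$ vertices. Note that $h\ge2$ by (S2). We first show that $V$ contains no deep binary tree whose labels are constant on each level. The argument reveals one coordinate at a time, in the spirit of Frankl and R\"odl \cite{FR}.

\begin{lemma}\label{lem:regular}
Suppose $\{0,1\}^s$ is identified with a subset of $V$ so that $\kappa(ab)$ depends only on the first position at which $a$ and $b$ differ. Then $s<8\log_2h$.
\end{lemma}

\begin{proof}
For $0\le j\le s$, choose $(a,b)$ uniformly among the pairs of strings which agree in their first $j$ positions, and choose $(c,d)$ independently in the same way. Let $p_j$ be the probability that $\pi$ is constant on $\{a,b\}\times\{c,d\}$. Clearly $p_s=1$. If $\rho_\gamma$ is the proportion of pairs of strings on which $\pi$ takes the value $\gamma$, then two applications of the Cauchy--Schwarz inequality, followed by convexity, give
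\[p_0\ge\sum_\gamma\rho_\gamma^4\ge h^{-3}.\]

Let $j<s$, and condition on the two common prefixes of length $j$. Let $\varepsilon$ be the indicator that $a,b$ differ in position $j+1$, and let $\eta$ be the corresponding indicator for $c,d$. The four values of $(\varepsilon,\eta)$ are equally likely. Let $P_{\varepsilon\eta}$ be the conditional probability that $\pi$ is constant on $\{a,b\}\times\{c,d\}$. If $\varepsilon=\eta=1$, then $\kappa(ab)=\kappa(cd)$, so $P_{11}=0$ by (S2).

To compare $P_{10}$ and $P_{00}$, fix $c$ and $d$. The strings extending the prefix of $a,b$ form two halves according to position $j+1$. Let $\alpha_\gamma$ and $\beta_\gamma$ be the proportions of strings $z$ in these halves with $\pi(z,c)=\pi(z,d)=\gamma$. The probability that $\pi$ is constant is $\sum_\gamma\alpha_\gamma\beta_\gamma$ when $\varepsilon=1$, and $\sum_\gamma(\alpha_\gamma^2+\beta_\gamma^2)/2$ when $\varepsilon=0$. Hence $P_{10}\le P_{00}$, and similarly $P_{01}\le P_{00}$.

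The average of $P_{00}$ over the prefixes is $p_{j+1}$, so $p_j\le\frac34p_{j+1}$. It follows that $h^{-3}\le(3/4)^s$, which gives $s<8\log_2h$.
\end{proof}

We now find such a tree by counting signatures. This is the argument used by Pach, Solymosi, and Tardos \cite{PST} for trees, and it parallels Pajor's proof of the Sauer--Shelah lemma.

Let $L=\lfloor\log_hn\rfloor$. We build a complete binary tree of depth $L$ whose nodes are subsets of $V$. The root is $V$, and the children of a node $X$ are the two sets given by (S1). This is possible because a node at depth $j<L$ has size at least $h^{L-j}\ge2$. Give each internal node a \emph{mark}, consisting of its depth and the value of $\kappa$ between its children. There are at most $hL$ marks.

Call a word $\lambda_1\cdots\lambda_s$ of marks a \emph{signature} of a node $X$ if $\{0,1\}^s$ can be mapped injectively to the leaves below $X$ with the following property: whenever two strings first differ in position $\ell$, the paths to their images separate at a node with mark $\lambda_\ell$. The empty word is a signature of every node, including the leaves. Choosing one vertex from each leaf and applying Lemma \ref{lem:regular}, we see that every signature has length less than $r=\lceil8\log_2h\rceil$.

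Let $X$ have mark $\lambda$ and children $A,B$. Every signature of $A$ or of $B$ is a signature of $X$. If $\omega$ is a signature of both, then $\lambda\omega$ is a signature of $X$. It is not a signature of either child, since $\lambda$ records the depth of $X$. Thus the number of signatures of $X$ is at least the sum of the numbers for $A$ and for $B$, and the root has at least $2^L$ signatures. Therefore
\[2^L\le(hL+1)^r.\]
This gives $L=O((\log h)^2)$, and so $\log n<(L+1)\log h=O((\log h)^3)$, as required. \qed

\section{Proof of Theorem \ref{thm:unique}}\label{sec:unique}

Let $k=\lfloor\log_2t\rfloor$, so that $k\ge2$ and $t<2^{k+1}$. Put
\[\mu=\left(\frac{\log n}{\log\log n}\right)^{1/k}\qquad\text{and}\qquad m=\lfloor\mu\rfloor.\]
Since $\mu\ge1$, we have $m\ge\max\{1,\mu/2\}$. The vertex set is $[n]$. For $x<y$, let
\begin{itemize}
\item $\nu=\nu(xy)$ be the largest integer such that $2^\nu$ divides $y-x$;
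\item $R$ be the largest positive integer such that $R^m$ divides $y-x$;
\item $q$ be the least prime which does not divide $y-x$, and let $Q=q^{m^{k-1}}$.
\end{itemize}
We give the edge $xy$ the color
\[\varphi(xy)=\big(\nu,\ R,\ x\bmod R,\ q,\ x\bmod Q,\ y\bmod Q\big).\]
The residues modulo $Q$ act as a hash function selected by the edge, and any two vertices agree under few of these functions. Hash functions indexed by colors also appear in the work of Conlon, Fox, Lee, and Sudakov on the grid Ramsey problem \cite{CFLSgrid}.

We have $\nu\le\log_2n$ and $R\le n^{1/m}$. The product of the primes below $q$ divides $y-x$, so Chebyshev's estimate gives $q=O(\log n)$. Hence the logarithm of the number of colors is at most
\[\frac{2\log n}{m}+O\big(m^{k-1}\log\log n\big)=O\left(\frac{\log n}{\mu}\right)=O\big((\log n)^{1-1/k}(\log\log n)^{1/k}\big),\]
with absolute implied constants.

The first lemma shows that a congruence along an edge passes to all edges of the same color.

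\begin{lemma}\label{lem:congruence}
Let $a$ be a positive integer. If $x\equiv y\pmod{a^m}$ and $\varphi(xy)=\varphi(x'y')$, then
\[x'\equiv y'\pmod{a^m}\qquad\text{and}\qquad x'\equiv y'\equiv x\equiv y\pmod a.\]
\end{lemma}

\begin{proof}
We may assume $x<y$ and $x'<y'$. If a prime has exponent $e$ in $y-x$, then it has exponent $\lfloor e/m\rfloor$ in $R$. So $a$ divides $R$. The two edges have the same $R$, so $a^m$ divides $y'-x'$. Their common color also gives $x'\equiv x\pmod R$, and the second assertion follows.
\end{proof}

From now on, let $S\subseteq[n]$ be a set of at least two vertices in which no color appears exactly once. We will show that $|S|\ge2^{k+1}$. Call two distinct edges inside $S$ \emph{partners} if they have the same color, so that every edge inside $S$ has a partner.

\begin{definition}
A set $T\subseteq S$ is \emph{closed} if every partner of an edge inside $T$ is either inside $T$ or disjoint from $T$. An \emph{$r$-chain} is a sequence $T_0\subseteq T_1\subseteq\cdots\subseteq T_r$ of subsets of $S$ with $|T_0|\ge2$ such that, for every $i<r$,
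\begin{enumerate}
\item[(C1)] $T_i$ is closed; and
\item[(C2)] every partner of an edge inside $T_i$ lies inside $T_{i+1}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:disjoint}
Every closed set $T$ with $|T|\ge2$ contains an edge which is disjoint from all of its partners.
\end{lemma}

\begin{proof}
Choose an edge $xy$ inside $T$ with $\nu(xy)$ as large as possible. Suppose a partner meets it, and name the vertices so that this partner is $xz$. Then $z\in T$, since $T$ is closed. Both $y-x$ and $z-x$ are odd multiples of $2^{\nu(xy)}$, so $\nu(yz)>\nu(xy)$. This contradicts the choice of $xy$.
\end{proof}

The main step is to find two disjoint shorter chains inside every chain.

\begin{lemma}\label{lem:chain}
If $0\le r\le k$ and $T_0\subseteq\cdots\subseteq T_r$ is an $r$-chain, then $|T_r|\ge2^{r+1}$.
\end{lemma}

\begin{proof}
We use induction on $r$. The case $r=0$ holds by definition, so let $r\ge1$. By Lemma \ref{lem:disjoint} and (C2), there are disjoint partners $xy$ and $x'y'$ inside $T_1$, where $x<y$ and $x'<y'$. Let $q$ be the prime in their common color, and put $Q_i=q^{m^{k-1-i}}$ for $0\le i\le k-1$. Then
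\[x\equiv x'\pmod{Q_0},\qquad y\equiv y'\pmod{Q_0},\qquad x\not\equiv y\pmod q.\]
For $0\le i\le r-1$, define
\[A_i=\{z\in T_{i+1}:z\equiv x\ (\mathrm{mod}\ Q_i)\}\qquad\text{and}\qquad B_i=\{z\in T_{i+1}:z\equiv y\ (\mathrm{mod}\ Q_i)\}.\]

We claim that $A_0,\ldots,A_{r-1}$ is an $(r-1)$-chain. The sets are nested because $Q_i=Q_{i+1}^m$, and $A_0$ contains the distinct vertices $x$ and $x'$. Let $i<r-1$, let $vz$ be an edge inside $A_i$, and let $v'z'$ be a partner of $vz$. Lemma \ref{lem:congruence} with $a=Q_{i+1}$ gives
\[v'\equiv z'\pmod{Q_i}\qquad\text{and}\qquad v'\equiv z'\equiv x\pmod{Q_{i+1}}.\]
The edge $vz$ lies inside $T_{i+1}$ and $i+1<r$, so $v'z'$ lies inside $T_{i+2}$. By the second congruence it lies inside $A_{i+1}$, which proves (C2). If $v'z'$ meets $A_i$, then it meets the closed set $T_{i+1}$ and so lies inside $T_{i+1}$. By the first congruence it then lies inside $A_i$, which proves (C1).

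In the same way, $B_0,\ldots,B_{r-1}$ is an $(r-1)$-chain. Since $q$ divides $Q_{r-1}$ and $x\not\equiv y\pmod q$, the sets $A_{r-1}$ and $B_{r-1}$ are disjoint. By induction,
\[|T_r|\ge|A_{r-1}|+|B_{r-1}|\ge2^r+2^r.\qedhere\]
\end{proof}

The constant sequence $T_0=\cdots=T_k=S$ is a $k$-chain, so Lemma \ref{lem:chain} gives $|S|\ge2^{k+1}>t$. Hence every clique on at least $2$ and at most $t$ vertices has a color which appears exactly once. This proves Theorem \ref{thm:unique}. \qed

\begin{proof}[Proof of Corollary \ref{cor:all}]
Take a coloring with $r=u(n,t)$ colors as in the definition of $u(n,t)$. A class of size one is odd, so $g(K_n,K_t)\le r$. Deleting an endpoint of a uniquely colored edge removes that color from a clique. We can do this $t-1$ times starting from any $K_t$, so $f(n,t,t-1)\le r$.

For the bound on codes we follow \cite{Alon}. Put $e=\binom t2$ and choose $s$ with $r^{e-1}<2^s\le2r^{e-1}$. Assign vectors in $\mathbb F_2^s$ to the colors one at a time, each time avoiding all sums of at most $e-1$ earlier vectors, including the empty sum. This is possible since there are at most $r^{e-1}$ such sums. Then no nonempty set of at most $e$ colors has vectors summing to zero.

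Let $\mathcal F$ be the family of graphs on $[n]$ for which the vectors of the colors of the edges sum to zero. It is a linear space of codimension at most $s$. In a copy of $K_t$, the colors of odd multiplicity form a nonempty set of size at most $e$, so no copy of $K_t$ belongs to $\mathcal F$. Thus $\mathcal F$ is a $K_t$-code, and $1/d_{K_t}(n)\le2r^{e-1}$. All three bounds now follow from Theorem \ref{thm:unique}.
\end{proof}

\end{document}
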